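\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fo}{\mathfrak o}
\newcommand{\C}{\mathbb C}
\newcommand{\LG}{{}^LG}
\newcommand{\LI}{{}^LI}
\newcommand{\Est}{{\rm E}_{\rm st}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
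\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Mirror symmetry for all nilpotent orbit closures\\ and their Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a mirror for every nilpotent orbit closure in every semisimple Lie algebra, whether or not the orbit is special. The mirror is a finite cover of a conjugacy class closure in the Langlands dual group. It is read off from a primitive ideal quantizing the orbit: the infinitesimal character gives the semisimple part of the class, and the left cell gives the unipotent part and the cover. We prove that the two varieties have the same stringy E-function. We then prove topological mirror symmetry, with an explicit gerbe, for the corresponding Hitchin systems with any number of such insertions. Both results rest on a $p$-adic limit formula, which expresses the nilpotent orbital integral attached to a primitive ideal through regular semisimple $\kappa$-orbital integrals.
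\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation from the ramified geometric Langlands program}

Let $G$ be a complex semisimple group and $\LG$ its Langlands dual. Hausel and Thaddeus \cite{HT} predicted that moduli spaces of Higgs bundles for dual groups have the same gerbe-twisted stringy Hodge numbers. For ${\rm SL}_n$ and ${\rm PGL}_n$ this was proved in \cite{GWZ,MS}. Gukov and Witten \cite{GW08,GW10} extended the picture to Higgs fields with simple poles. If the residue is constrained to a nilpotent orbit closure, the first problem is to identify the dual constraint.

Fu, Ruan and Wen \cite{FRW} proposed to look first for a mirror of the orbit closure itself, in the sense of Batyrev's stringy E-function \cite{Ba}. In types $B$ and $C$ they found mirror pairs among covers of Springer dual Richardson orbits, and made a conjecture for special orbits. A non-special orbit has no Springer dual, and in that case they left even the formulation open. For Hitchin systems with nilpotent residues, topological mirror symmetry was proved in type $A$ by Shen \cite{Sh}, and for Richardson orbits of types $B$ and $C$ by Wang, Wen and Wen \cite{WWW}. These results all use symplectic resolutions, which do not exist for nonzero rigid orbits.

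In this paper we solve both the local and the global problem, for all nilpotent orbits in all types.

\subsection{Guiding philosophy: primitive ideals}\label{s.philosophy}

\begin{example}
The minimal orbit of $G_2$ is not special. By \cite[Proposition 5.11]{FRW}, its closure has stringy E-function $q^6+q^3$, where $q=uv$. This is the E-polynomial of $G_2/{\rm SL}_3$, a \emph{semisimple} conjugacy class of the dual group. The root system $A_2$ also appears in the quantization of the orbit, as the integral root system of the Joseph ideal.
\end{example}

The idea that the central character of a quantization should give the semisimple part of the dual class is due to Gukov and Witten \cite{GW10}. We find that the whole mirror is determined by a primitive ideal.

Let $I\subset U(\g)$ be a primitive ideal with regular dominant infinitesimal character $\lambda$ and associated variety $\overline{\cO}$. By Losev \cite{Lo11,LP}, the algebra $U(\g)/I$ is microlocally a quantized Azumaya algebra on a finite $G_{\rm ad}$-equivariant cover
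\[
X_I\longrightarrow \cO .
\]
We denote the equivariant Brauer class of this Azumaya algebra by $\alpha_I$.

Let $M\subset \LG_{\rm ad}$ be the connected subgroup of maximal rank whose roots are the coroots of $G$ that are integral on $\lambda$. Its Weyl group is the integral Weyl group $W_\lambda$. Write $L(\nu)$ for the simple module of highest weight $\nu-\rho$. Then $I=\Ann L(w\lambda)$ for some $w\in W_\lambda$, and we put
\[
\LI=\Ann L_{\m}(w\,{}^L\!\rho)\subset U(\m).
\]
Here ${}^L\!\rho$ is the half-sum of the positive roots of $\LG$, which is a regular dominant integral weight for $\m$. Thus $I$ and $\LI$ correspond to the same left cell of $W_\lambda$.

Put $\xi=\lambda-\rho$ and $\kappa=\exp(2\pi i\xi)\in\LG_{\rm sc}$. If $\xi$ is irrational, replace it by a rational weight with the same integral coroots and the same values on them. The \emph{mirror} of $X_I$ is
\[
\cC_I=\LG_{\rm ad}\times^{M}X_{\LI}.
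\]
It is a finite cover of the conjugacy class of $\kappa\exp(e')$ in $\LG_{\rm sc}$, where $e'\in\m$ lies in the open orbit of the associated variety of $\LI$.

\subsection{Mirror symmetry for orbit closures}

The stringy E-function twisted by a Brauer class is defined in Section \ref{s.E}. Let $\widetilde\cO$ denote the normalization of $\overline\cO$.

\begin{theorem}\label{t.local}
Let $\g$ be any complex semisimple Lie algebra.
\begin{itemize}
\item[(1)] For every $I$ as above, $\dim X_I=\dim\cC_I$ and $\Est(X_I,\alpha_I)=\Est(\cC_I,\alpha_{\LI})$.
\item[(2)] For every nilpotent orbit $\cO\subset\g$ there is an $I$ with $X_I=\cO$ and $\alpha_I=0$. For any such $I$, Batyrev's untwisted stringy E-functions satisfy
\[
\Est(\widetilde\cO)=\Est(\Spec\C[\cC_I]).
\]
\end{itemize}
\end{theorem}

\begin{example}\label{e.E8}
By \cite{Pr}, the maximal ideals with the following infinitesimal characters quantize four rigid non-special orbits of $E_8$:
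\[
\begin{array}{c|cccc}
\cO&4A_1&2A_2+2A_1&2A_3&A_4+A_3\\ \hline
\lambda&\rho/2&\rho/3&\rho/4&\rho/5\\
M&D_8&A_8&D_5A_3&A_4A_4
\end{array}
\]
Here $\LI$ has finite codimension, so the mirror is the semisimple class $E_8/M$. For instance, $\Est(\widetilde\cO_{A_4+A_3})=|E_8(q)|/|{\rm SL}_5(q)|^2$.
\end{example}

\subsection{Mirror symmetry for Hitchin systems}

Let $C$ be a smooth projective curve of genus at least two, and let $D=x_1+\dots+x_k$ be a reduced divisor. Choose ideals $\mathbf I=(I_1,\dots,I_k)$ as above, with associated $\xi_i$ and $M_i$. We consider the neutral components of two moduli spaces.
\begin{itemize}
\item $\cM(G,\mathbf I)$ parametrizes $G$-Higgs bundles with simple poles along $D$, together with a lift of the residue at $x_i$ to $X_{I_i}$.
\item $\cM(\LG,{}^L\mathbf I)$ parametrizes parahoric $\LG$-Higgs bundles of weight $\xi_i$ at $x_i$, together with a lift of the Levi residue in $\m_i$ to $X_{\LI_i}$.
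\end{itemize}
They carry Brauer classes $\alpha=\sum\alpha_{I_i}$ and ${}^L\alpha=\sum\alpha_{\LI_i}$, and they map to the same Hitchin base $\cA$. Their stringy E-functions are those of any crepant model that is proper over $\cA$. Precise definitions are given in Sections \ref{s.E} and \ref{s.moduli}.

\begin{theorem}\label{t.global}
For every semisimple group $G$ and every $\mathbf I$,
\[
\Est\big(\cM(G,\mathbf I),\alpha\big)=\Est\big(\cM(\LG,{}^L\mathbf I),{}^L\alpha\big).
\]
In particular, the untwisted Hitchin system with residues in arbitrary nilpotent orbit closures $\overline\cO_1,\dots,\overline\cO_k$ has a parahoric Hitchin system for $\LG$ as a topological mirror.
\end{theorem}

By Example \ref{e.E8}, this has content even for the self-dual group $E_8$. We prove the stronger statement that the twisted $p$-adic Liouville measures have the same direct image on the Hitchin base. We do not construct an isomorphism of cohomology groups.

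The main new tool is Theorem \ref{t.limit}. It obtains the twisted $p$-adic measure on $X_I$ as a limit of regular semisimple $\kappa$-orbital integrals, averaged against a representation of $W_\lambda$ determined by the left cell. The same representation occurs for $\LI$, so both theorems reduce to regular semisimple residues. There we use the fundamental lemma \cite{Ngo} in the local case, and the Tate duality argument of Groechenig, Wyss and Ziegler \cite{GWZ} in the global case.

Theorem \ref{t.limit} is a $p$-adic analogue of the limit formulas for complex groups in \cite{HK84,Ro}. Its proof uses the $\cD$-modules of Hotta and Kashiwara \cite{HK85} and the test functions of Barbasch--Moy and DeBacker \cite{BM,DeB}. Related results are Waldspurger's endoscopic transfer of nilpotent orbital integrals for classical groups \cite{Wa}, the theorem of Losev and Ostrik \cite{LO} for integral $\lambda$, and Lusztig's work on restrictions of character sheaves \cite{Lu15}.

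The paper is organized as follows. Section 2 relates twisted stringy E-functions to $p$-adic integrals. Section 3 computes $(X_I,\alpha_I)$ in terms of Springer theory, and Section 4 proves the limit formula. Sections 5 and 6 prove Theorems \ref{t.local} and \ref{t.global}. Section 7 returns to special orbits.

\emph{Notation.} Lie algebras are identified with their duals by rational invariant forms, chosen so that $\ft\simeq\ft^*={}^L\ft$ is an isometry. A symplectic variety of dimension $2d$ carries the volume form $\omega^d/d!$.

\section{Stringy E-functions and $p$-adic integrals}\label{s.E}

Let $U$ be a smooth complex variety of pure dimension, with a nowhere vanishing top form $\Omega$, a Brauer class $\alpha$, and a morphism $\pi:U\to\mathbb A^r$. Embed $U$ in a smooth variety $Y$, proper over $\mathbb A^r$, with simple normal crossing boundary $\bigcup_{j\in J}D_j$. Put $a_j={\rm ord}_{D_j}\Omega$. We call the data \emph{canonical} if all $a_j\ge0$.

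Let $z_j$ be a local equation of $D_j$. For $\mathbf n\in\mathbb N^J$, adjoin $(z_j/t^{n_j})^{\pm1}$ to $Y\times\mathbb A^1_t$. This gives a smooth family $Y_{\mathbf n}\to\mathbb A^1$, equal to $U\times\mathbb G_m$ over $t\neq0$. Its special fibre $N_{\mathbf n}$ is a torus bundle over the open stratum indexed by $\{j\mid n_j>0\}$. The residue of $\alpha$ along $N_{\mathbf n}$ is a rank one local system $\mathcal L_{\mathbf n}$ of finite order. For canonical data, set
\begin{equation}\label{eq.Est}
\Est(U,\alpha)=\sum_{\mathbf n}{\rm E}(N_{\mathbf n},\mathcal L_{\mathbf n})\,(uv)^{-\sum n_j(a_j+1)} .
\end{equation}

On the henselization at the generic point of a stratum, $\alpha$ is a sum of an unramified class and of symbols $(\chi,z_j)$ and $(z_i,z_j)$, with $\chi$ unramified. Hence $\mathcal L_{\mathbf n}$ is periodic in the nonzero $n_j$, and \eqref{eq.Est} is a rational function.

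Suppose that $\alpha=0$, and that $U$ is birational over $\mathbb A^r$ to a normal variety $V$, proper over $\mathbb A^r$, on which $\Omega$ has neither zeros nor poles. Summing the geometric series then gives Batyrev's $\Est(V)$. See \cite{HT,GWZ,GS} for other treatments of gerbe twists.

We spread out all data over a smooth $\mathbb Z$-algebra $R\subset\C$, which may be enlarged finitely many times. An \emph{admissible field} is a finite unramified extension $F/\mathbb Q_p$, with integers $\fo$ and residue field $\mathbb F_q$, equipped with a map $R\to\fo$. In particular, we may assume that $p$ is large and that $F$ contains any fixed roots of unity. For $x\in U(F)$, put $\alpha(x)=\exp(2\pi i\,{\rm inv}(x^*\alpha))$, and define
\[
\vol_F(U,\alpha)=\int_{U(F)\cap\pi^{-1}(\fo^r)}\alpha(x)\,|\Omega| .
\]

\begin{lemma}\label{l.padic}
For canonical data this integral converges absolutely. Two canonical data of the same dimension that have the same $\vol_F$ for all admissible $F$ have the same $\Est$. In particular, $\Est$ is independent of $Y$ and is unchanged by shrinking $U$.
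\end{lemma}
\begin{proof}
The points of $Y(\fo)$ with ${\rm val}(z_j)=n_j$ are the $\fo$-points of $Y_{\mathbf n}$ with $t=p$. Such a point $x$ is transversal to $N_{\mathbf n}$, so $\alpha(x)$ is the Frobenius eigenvalue of $\mathcal L_{\mathbf n}$ at its reduction. Each residue disc has volume $q^{-\dim U-\sum n_j(a_j+1)}$. Hence $q^{\dim U}\vol_F$ is given by \eqref{eq.Est}, with twisted point counts in place of E-polynomials.

After clearing denominators, an equality of volumes becomes a linear relation among the twisted point counts of finitely many varieties. This relation holds at all finite field valued points of $R$. Chebotarev's theorem and $p$-adic Hodge theory turn it into the same relation among E-polynomials, as in \cite[\S2]{GWZ}.
\end{proof}

For a nilpotent cover $X$ we take $\pi$ to be the moment map. The symplectic form extends to any resolution of $\Spec\C[X]$ \cite{Be}, so these data are canonical. The same holds for $\cC_I$, with $\pi$ the map to $\LG_{\rm sc}\subset\mathbb A^r$. Its volume form is the product of the one on $X_{\LI}$ and an invariant one on $\LG_{\rm ad}/M$.

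\section{Primitive ideals and Springer theory}

In this section and the next, $H$ is a connected reductive group with maximal torus $T$, Weyl group $W$ and $N$ positive roots. We fix a primitive ideal $I\subset U(\h)$ with regular dominant infinitesimal character $\lambda$, and with associated variety $\overline\cO$ of dimension $2d$. We assume that $H$ is adjoint or that $\lambda$ is integral. In both cases
\[
W_\lambda=\{w\in W\mid w\lambda-\lambda\in X^*(T)\}.
\]

\subsection{The cover attached to a primitive ideal}

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $e\in\cO$. Let $Q\subset H$ be its centralizer and $\mathcal W$ the finite W-algebra. We use the following results of Losev \cite{Lo11}; see also \cite[\S3]{LP}.

\begin{itemize}
\item[(W1)] There is an exact monoidal functor $\bullet_\dagger$ from Harish-Chandra bimodules to $Q$-equivariant $\mathcal W$-bimodules. For a bimodule supported on $\overline\cO$, the dimension of its image is its multiplicity along $\cO$.
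\item[(W2)] $B_I:=(U(\h)/I)_\dagger=\bigoplus_{y\in\Sigma}\End(V_y)$, where $\Sigma$ is a transitive $Q/Q^\circ$-set.
\item[(W3)] Form Rees algebras with $\deg\h=2$. The completion $\widehat A$ of $R_\hbar(U(\h)/I)$ at $e$ is $Q$-equivariantly isomorphic to $\widehat{\mathbb A}\,\widehat\otimes\,R_\hbar(B_I)^\wedge$. Here $\widehat{\mathbb A}$ is the formal Weyl algebra of $T_e\cO$, and $R_\hbar(B_I)\subset\C[\hbar]+\hbar^2B_I[\hbar]$.
\end{itemize}

The cover is $X_I=H\times^{Z_H(e)}\Sigma$, and $\alpha_I$ is the class of the equivariant Azumaya algebra with fibres $\End(V_y)$.

For commuting elements $s,t\in Q$ of finite order, put
\begin{equation}\label{eq.chi}
\chi_I(s,t)=\tr\big(t,\ B_I/\langle ba-s^{-1}(a)b\rangle\big).
\end{equation}
Each $y\in\Sigma$ fixed by $s$ contributes a line to this quotient. So $\chi_I(s,t)$ is the sum, over the $y$ fixed by both $s$ and $t$, of the scalar commutator of lifts of $s$ and $t$ to ${\rm GL}(V_y)$.

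\begin{lemma}\label{l.exist}
If $H$ is adjoint, then for every nilpotent orbit $\cO$ there is an $I$ with $X_I=\cO$ and $\alpha_I=0$.
\end{lemma}
\begin{proof}
The algebra $\C[\cO]$ has a Hamiltonian quantization \cite{Lo18}. The kernel $J$ of the quantum moment map is a primitive ideal of multiplicity one, so $B_J=\C$. Its dominant infinitesimal character $\lambda_0$ may be singular, so we translate to $\lambda=\lambda_0+2\rho$.

By Beilinson--Bernstein localization, $J=\Ann\Gamma(\mathcal F)$ for a simple $\cD_{\lambda_0}$-module $\mathcal F$ on the flag variety, and $\Gamma(\mathcal F(2\rho))$ is a simple module. Let $I$ be its annihilator. Global differential operators between the two twists give maps in both directions between these two simple modules. Let $P$ and $P'$ be the resulting spaces of maps. They are Harish-Chandra bimodules for $H$. They are nonzero, since localization is an equivalence at $\lambda$ and $\Gamma$ is exact at $\lambda_0$.

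By simplicity, $PP'$ and $P'P$ are nonzero ideals in $U(\h)/I$ and $U(\h)/J$. These two algebras therefore have the same associated variety, and their quotients by these ideals have smaller ones. By (W1), $P_\dagger$ is a $Q$-equivariant Morita equivalence between $B_I$ and $\C$. Thus $B_I=\End(P_\dagger)$ for a linear representation $P_\dagger$ of $Q$.
\end{proof}

\subsection{The representation attached to a primitive ideal}

Let $\Delta$ be the Weyl denominator, and put
\[
\Phi_I={\rm span}\{\Delta\cdot{\rm ch}\,L(w\lambda)\mid w\in W_\lambda,\ I\cdot L(w\lambda)=0\}\subset\bigoplus_{y\in W_\lambda}\C\,e^{y\lambda}.
\]
This is a representation of $W_\lambda$, the \emph{left cone} of $I$. It is filtered by the left cell representations of the primitive ideals containing $I$.

By Kazhdan--Lusztig theory, the coefficients of these numerators and the inclusions between primitive ideals depend only on the Coxeter group $W_\lambda$. By Joseph's theorem on Goldie rank polynomials, $N-d$ depends only on $W_\lambda$ and the cell. See \cite{Ja,So} for these facts. In the setting of Section \ref{s.philosophy}, they show that $\LI$ is well defined and that
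\begin{equation}\label{eq.same}
\Phi_I\simeq\Phi_{\LI},\qquad N-d={}^LN-{}^Ld,
\end{equation}
where ${}^LN$ and ${}^Ld$ refer to $M$ and $\LI$. The second equality says that $\dim X_I=\dim\cC_I$.

The group $\widetilde W=X_*(T)\rtimes W$ acts on $\ft$, with a cocharacter $c$ translating by $2\pi ic$. The space of functions
\[
R_I=\bigoplus_{v\in W/W_\lambda}v\,\Phi_I
\]
is a representation of $\widetilde W$, induced from $X_*(T)\rtimes W_\lambda$.

Let $s=\exp(2\pi ix)\in T$ have finite order. Denote by $H^s$ its centralizer, by $W_s$ the Weyl group of $\h^s$, and by $W(s)\supset W_s$ its stabilizer in $W$. We identify $W(s)$ with the stabilizer of $2\pi ix$ in $\widetilde W$. Thus $y\in W(s)$ acts on $R_I$ through the lift with translation part $x-yx$.

For a nilpotent $e\in\h^s$, let $\cB^s_e$ be its Springer fibre in $\h^s$. The cohomology $H^i(\cB_e^s)$ carries an action of the pairs $(t,y)\in Z_{H^s}(e)\times W(s)$ that have the same image in $\pi_0(H^s)$. We normalize this Springer action so that $H^0$ is trivial.

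\begin{proposition}\label{p.micro}
Put $V^i=(H^i(\cB^s_e)\otimes R_I^*)^{W_s}$ and $b=\dim\cB^s_e$.
\begin{itemize}
\item[(1)] If $e\notin\overline\cO$, then $V^i=0$ for all $i$.
\item[(2)] If $e\in\cO$, then $V^i=0$ for $i\ne2b$. Choose the triple $(e,h,f)$ in $\h^s$. Then $\tr(t,V^{2b})=\chi_I(s,t)$ for every $t\in Q$ of finite order commuting with $s$.
\end{itemize}
\end{proposition}

\begin{proof}
View $U(\h)$ as the left invariant operators on $H$, and consider the equivariant module
\[
\cN_I=\cD_H/\cD_H(\ad\h+I).
\]
Its characteristic variety lies in $Z=\{(g,Y)\mid Y\in\overline\cO,\ gY=Y\}$. Over $\cO$, the scheme $Z$ is the preimage of the diagonal under the smooth map $H\times\cO\to\cO\times\cO$. So it is smooth of codimension $2d$ in $H\times\cO$.

For $e\in\cO$, complete the associated graded of a $t$-stable good filtration at $(s,e)$. The Grothendieck group of $\langle t\rangle$-equivariant coherent sheaves supported on the completion of $Z$ is the representation ring of $\langle t\rangle$. We thus obtain a virtual representation $\mathbf m$ of $\langle t\rangle$. It depends only on the completed Rees module with $\hbar$ inverted, because any two lattices in that module have the same class modulo $\hbar$. We compute $\mathbf m$ in two ways.

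\medskip\noindent\emph{Step 1: the solutions of $\cN_I$.}
If $I$ is replaced by the kernel of its central character, the resulting module is the direct image of a rank one local system under the Grothendieck--Springer map \cite[\S1]{Gi}. The reference treats simply connected groups, and the general case follows by pulling back along an isogeny. The Grothendieck--Springer map is small, so this module is the minimal extension of a semisimple local system on the regular semisimple locus. The same is then true of its quotient $\cN_I$.

On the regular part of $T$, the locally invariant functions with infinitesimal character $\lambda$ are the combinations
\[
\theta=\sum_{w\in W}c_w\,{\rm ch}\,L(w\lambda).
\]
For $u\in U(\h)$, the restriction of $u\theta$ to $T$ is $g\mapsto\sum c_w\tr(gu,L(w\lambda))$. Indeed, both are obtained from $\theta|_T$ by applying the radial part of $u$.

For a fixed weight, the nonzero weight spaces of the $L(w\lambda)$ are pairwise non-isomorphic simple $U(\h)^T$-modules. Hence $I\theta=0$ if and only if $I$ kills every $L(w\lambda)$ with $c_w\ne0$. The space of numerators $\Delta\theta$ of solutions is therefore $\widetilde W$-stable and has $\Phi_I$ as its $e^\lambda$-eigenspace for $X_*(T)$. So it equals $R_I$.

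\medskip\noindent\emph{Step 2: computation by Springer theory.}
Restrict $\cN_I$ to the transversal slice $s\exp(\h^s)$, near $s$. This does not change $\mathbf m$. Let $\mathcal G$ and $\mathcal S$ be the Grothendieck--Springer and Springer $\cD$-modules on $\h^s$. Let $\epsilon$ be the character by which $W(s)$ acts on the product of the positive roots of $\h^s$. It acts on $\Delta$ by the same character. By Step 1, the restriction of $\cN_I$ is analytically isomorphic to $(\mathcal G\otimes\epsilon\otimes R_I^*)^{W_s}$, compatibly with $H^s$.

Normalize the Fourier transform ${\sf F}$ so that it sends the delta module at $0$ to the structure sheaf. By \cite{HK84}, ${\sf F}(\mathcal S)$ is isomorphic to $\mathcal G$, equivariantly up to a character. The summand of $\mathcal S$ supported at $0$ has fibre $H^{\rm top}(\cB^s_0)=\epsilon$, so this character is $\epsilon$. Hence the restriction of $\cN_I$ is
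\[
{\sf F}(\mathcal K),\qquad \mathcal K=(\mathcal S\otimes R_I^*)^{W_s}.
\]

The module $\mathcal K$ is $\mathbb G_m$-equivariant. Filtering $\mathcal K$ and ${\sf F}(\mathcal K)$ by the same homogeneous generators gives the same associated graded module, up to the character $\det\h^s$. In particular, $\mathcal K$ is supported on $\overline\cO\cap\h^s$. The stalks of $\mathcal K$ at $e$ are the $V^i$, which proves (1).

The set $\cO\cap\h^s$ is a disjoint union of open and closed orbits. So for $e\in\cO$, the module $\mathcal K$ is near $e$ the direct image of a local system on the orbit of $e$, with fibre $V^{2b}$, and the other $V^i$ vanish. This orbit is symplectic, so the determinant of its normal space is $\det\h^s$, just as for the orbit $0$. With our normalization of ${\sf F}$, we conclude that $\mathbf m=V^{2b}$.

\medskip\noindent\emph{Step 3: computation by the W-algebra.}
Since $\cD(H)=\C[H]\otimes U(\h)$, we have
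\[
\cN_I=\big(\C[H]\otimes U(\h)/I\big)\big/\langle\, na-g^{-1}(a)n\,\rangle ,
\]
where $g$ is the variable point of $H$. Here $a$ may run over $\h$ or, equivalently, over the whole algebra. Write $\partial_a(n)=na-g^{-1}(a)n$. These operators are $\cD$-linear.

By (W3), $A'=\widehat{\mathbb A}\otimes B_I$ is a finite overring of $\widehat A$, and the two rings agree once $\hbar$ is inverted. The ring $A'$ is stable under $Q$ and under the derivations $\hbar^{-2}[\h,\cdot\,]$. So we may compute $\mathbf m$ from
\[
N'/\textstyle\sum_{a\in A'}\partial_aN',\qquad N'=\C[H]^\wedge_s\,\widehat\otimes\,A',
\]
provided that this quotient has no $\hbar$-torsion.

First divide by the $\partial_a$ with $a\in B_I$. As $B_I$ is separable, the result $N''$ is a direct summand of $N'$. Thus $N''$ is $\hbar$-flat, and $N''/\hbar$ is a free module over the completed local ring of $H\times\cO$. Its fibre is the space in \eqref{eq.chi}.

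It remains to divide by $\partial_{v_1},\dots,\partial_{v_{2d}}$, where the $v_i$ are the generators of $\widehat{\mathbb A}$. These operators commute, since the $[v_i,v_j]$ are scalars. Modulo $\hbar$, they are multiplication by the functions $v_i(Y)-v_i(gY)$, which form a regular sequence defining $Z$. Their Koszul complex is therefore a resolution. The quotient is $\hbar$-flat, and its reduction is a free module over the completion of $Z$ with the same fibre. Hence $\tr(t,\mathbf m)=\chi_I(s,t)$, which proves (2).
\end{proof}

\section{A $p$-adic limit formula}

Let $H$ be split over $\fo$, with $F$ admissible. For $\beta\in H^1(F,H)$, let $H_\beta$, $\h_\beta$ and $X_\beta$ denote the twisted forms. A \emph{test function} is a family $\phi=(\phi_\beta)$ with $\phi_\beta\in C_c^\infty(\h_\beta(F))$. For an equivariant cover $X$ of an adjoint orbit and an equivariant Brauer class $\alpha$, put
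\[
\mu_{X,\alpha}(\phi)=\sum_\beta\int_{X_\beta(F)}\phi_\beta\cdot\alpha ,
\]
using the Liouville measure.

Let $\varphi$ be the Frobenius. For $w\in W_\lambda$, choose $\gamma_w\in\ft(\fo^{\rm ur})$ with regular reduction and with $w\varphi(\gamma_w)=\gamma_w$. Let $\gamma=p^{2n}\gamma_w$. The rational orbits in $\bigsqcup_\beta\h_\beta(F)$ that are geometrically conjugate to $\gamma$ are indexed by
\[
H^1(F,T_w)\simeq\big(X_*(T)/(1-w)X_*(T)\big)_{\rm tors},
\]
with $0$ corresponding to the Kostant section. Write $\mu_\gamma^c$ for their Liouville measures, and define the $\kappa$-orbital integral
\[
\mu_{\gamma,\lambda}=\sum_{c}e^{2\pi i\langle\lambda,c\rangle}\mu^c_\gamma .
\]
Reversing the sign of the isomorphism above replaces $\mu_{\gamma,\lambda}$ by its complex conjugate. We fix this universal sign so that no complex conjugation appears in the next theorem. In the applications one side of each identity is real, so the choice has no effect.

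\begin{theorem}\label{t.limit}
For every test function $\phi$,
\[
\mu_{X_I,\alpha_I}(\phi)=\lim_{n\to\infty}\frac{q^{(2n+1)(N-d)}}{|W_\lambda|}\sum_{w\in W_\lambda}\tr(w,\Phi_I)\,\mu_{p^{2n}\gamma_w,\lambda}(\phi).
\]
\end{theorem}

\begin{proof}
Put $\nu=|W_\lambda|^{-1}\sum_w\tr(w,\Phi_I)\mu_{\gamma_w,\lambda}$. Let $\mathcal T$ be the span of the characteristic functions of cosets of parahoric lattices in the $\h_\beta(F)$.

DeBacker's homogeneity theorem \cite[Theorem 2.1.5]{DeB} says that, for large $p$, an invariant distribution supported on the union of the parahoric lattices agrees on $\mathcal T$ with a combination of nilpotent orbital integrals. So
\[
\nu=\sum_ec_e\,\mu_e\quad\text{on }\mathcal T,
\]
where $e$ runs over the rational nilpotent orbits in all the $\h_\beta(F)$.

For large $n$ the function $\phi(p^{2n}\cdot)$ lies in $\mathcal T$. By homogeneity of Liouville measures, the expression under the limit then equals
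\[
q^{N-d}\sum_eq^{n(\dim He-2d)}\,c_e\,\mu_e(\phi).
\]
It therefore suffices to determine $c_e$ when $\dim He\ge2d$.

\medskip\noindent\emph{Step 1: a test function for each rational orbit.}
Fix a triple $(e,h,f)$ over $R$, with centralizer $Q$. The rational forms of its orbit are indexed by $H^1(F,Q)$. By \cite{CGR}, they all come from a fixed finite subgroup of $Q$. We may assume that this subgroup is constant of order $m$, and that $q\equiv1\pmod m$.

Such a class is then given by commuting elements $s,t\in Q$. They are the images of the inertia generator $\iota$ and of $\varphi$ in the Galois group of $F'=F^{\rm ur}(p^{1/m})$. Thus
\[
e\in\h_\beta(F)=\{Y\in\h(F')\mid s\iota(Y)=Y=t\varphi(Y)\}.
\]
After conjugation, we may assume that $s=\exp(2\pi ix)\in T$ and that $t$ normalizes $T$. Let $\tau\in W(s)$ be the image of $t$.

If $e\in\cO$, the rational points of $X_{I,\beta}$ above $e$ are the $y\in\Sigma$ fixed by $s$ and $t$. At such a point the Azumaya algebra is similar to a cyclic algebra, whose invariant is given by the commutator of $s$ and $t$ on $V_y$. So the coefficient of $\mu_e$ in $\mu_{X_I,\alpha_I}$ is $\chi_I(s,t)$.

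Let $\Lambda$ be the set of integral elements of $\h_\beta(F)\subset\h(F')$. By tame descent it is a parahoric lattice. Reduction maps it onto the $t\varphi$-fixed points of $\h^s(\overline{\mathbb F}_q)$. Denote the kernel by $\Lambda^+$, and the corresponding congruence subgroup by $K^+$.

Suppose that $Y\in\Lambda$ is equal to $e$ or has regular reduction $\bar Y$. In the symplectic space $\h_\beta(F)/\h_\beta(F)^Y$, the lattice dual to the image of $\Lambda^+$ is the image of $p^{-1}\Lambda$. Hence
\begin{equation}\label{eq.vol}
\vol(K^+Y)=q^{-(\dim HY+\dim H^s\bar Y)/2}.
\end{equation}

Let $S=e+(\h^s)^f$ be the Slodowy slice, and let $\phi_e$ be the characteristic function of its preimage in $\Lambda$. The unipotent group with Lie algebra $\h^s_{\le-2}$ acts freely on $e+\h^s_{\le0}$, with section $S$. Averaging $\phi_e$ over lifts of this group thus gives an element of $\mathcal T$, so $\nu(\phi_e)=\sum c_{e'}\mu_{e'}(\phi_e)$.

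By Hensel's lemma, the support of $\phi_e$ is $K^+(e+\h^f\cap\Lambda)$. It meets the rational orbit of $e$ in $K^+e$, and every other nilpotent orbit that meets it has larger dimension.

\medskip\noindent\emph{Step 2: the value $\nu(\phi_e)$.}
Let $Y\in\Lambda$ be geometrically conjugate to $\gamma_w$. Its reduction is $(H^s)^\circ$-conjugate to $v\bar\gamma_w$ for a unique $v\in W_s\backslash W$. Rationality forces $y:=vwv^{-1}\in W_s\tau$. Conversely, each rational point with such invariants lifts to exactly one $K^+$-orbit of such $Y$.

We compute the class $c$ of $Y$. Up to $K^+$, we can write $Y=g\cdot v\gamma_w$ with $g\in (H^s)^\circ(\fo^{\rm ur})$. The corresponding cocycle in the normalizer of $T$ sends $\iota$ to $s$ and $\varphi$ to an integral lift of $y$. For the Kostant point, it sends $\iota$ to $1$ and, by Lang's theorem, $\varphi$ to the same lift. So the relative class in $H^1(F,T_y)$ is
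\[
\iota\mapsto s,\qquad\varphi\mapsto1 .
\]
Since $s=\iota(p^x)/p^x$, this is cohomologous to the unramified cocycle $\varphi\mapsto p^{\,x-yx}$. Therefore $c=v^{-1}(x-yx)$, up to the universal sign.

Let $N_s$ be the number of positive roots of $\h^s$. Let $S_y$ be the set of rational points in the fibre of $S\to\ft/W_s$ over $v\bar\gamma_w$. By Slodowy's construction of the Springer representations \cite{Sl}, the cohomology of this smooth fibre is $H^*(\cB^s_e)$, with the Springer action as monodromy. The Lefschetz formula thus expresses $|S_y|$ as the trace of Frobenius, twisted by $(t,y)$, on $H^*(\cB^s_e)^*(-2b)$. In particular, $|S_y|$ depends only on $y$.

Combining \eqref{eq.vol} with the formula for an induced character, we get
\[
\nu(\phi_e)=q^{-N-N_s}\,\frac1{|W_s|}\sum_{y\in W_s\tau}\tr(y,R_I)\,|S_y| .
\]
The average over $W_s\tau$ is the trace of $t$ and Frobenius on the $W_s$-invariants, that is, on the spaces $V^i$ of Proposition \ref{p.micro} (up to duality).

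If $e\notin\overline\cO$, this gives $\nu(\phi_e)=0$. If $e\in\cO$, only $H^{2b}$ contributes. Frobenius acts on $H^{2b}(\cB_e^s)^*(-2b)$ by $q^b$, as we may assume that the components of $\cB^s_e$ are defined over $R$. Thus
\[
\nu(\phi_e)=q^{-N-N_s+b}\chi_I(s,t).
\]

\medskip\noindent\emph{Step 3: conclusion.}
By descending induction on dimension, $c_e=0$ whenever $\dim He\ge2d$ and $e\notin\cO$. For $e\in\cO$, formula \eqref{eq.vol} gives $\mu_e(\phi_e)=q^{-d-N_s+b}$. Hence $c_e=q^{d-N}\chi_I(s,t)$, which proves the theorem.
\end{proof}

\section{Mirror symmetry for orbit closures}

We now prove Theorem \ref{t.local}. For $w\in W_\lambda$, choose $\gamma_w$ with regular reduction in $\g$, and view it also in ${}^L\ft\subset\m$.

The endoscopic group of $G_{\rm ad}$ attached to $\kappa$ is the Langlands dual of $M$. Ng\^o's fundamental lemma \cite[Th\'eor\`eme 1]{Ngo} identifies the normalized $\kappa$-orbital integrals of $1_{\g(\fo)}$ with the stable orbital integrals of the unit for that group. His non-standard fundamental lemma \cite[Th\'eor\`eme 2]{Ngo} identifies these with the stable orbital integrals of $1_{\m(\fo)}$. Both hold over $F$ for large $p$ \cite{CHL}.

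The Liouville measure of a regular semisimple orbit is the quotient measure multiplied by the square root of the absolute value of the discriminant. So for $\gamma=p^{2n}\gamma_w$ the two lemmas give
\begin{equation}\label{eq.FL}
\frac{\mu_{\gamma,\xi}(1_{\g(\fo)})}{\vol G_{\rm ad}(\fo)}=\frac{\mu_{\gamma,0}(1_{\m(\fo)})}{\vol M(\fo)} .
\end{equation}

These test functions live on the trivial inner forms, so only classes $c$ from the coroot lattices contribute. We may therefore replace $\xi$ by $\lambda$ on the left and $0$ by ${}^L\!\rho$ on the right. Now apply Theorem \ref{t.limit} to $(G_{\rm ad},I)$ and to $(M,\LI)$. By \eqref{eq.same}, the averages and the normalizing factors agree. Hence
\[
\vol_F(X_I,\alpha_I)=\frac{\vol G_{\rm ad}(\fo)}{\vol M(\fo)}\,\vol_F(X_{\LI},\alpha_{\LI}).
\]

The groups $G_{\rm ad}(\fo)$ and $\LG_{\rm ad}(\fo)$ have the same volume. By Lang's theorem, $\LG_{\rm ad}(\fo)$ acts transitively on $(\LG_{\rm ad}/M)(\fo)$. The right side is thus $\vol_F(\cC_I,\alpha_{\LI})$, and (1) follows from Lemma \ref{l.padic}.

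The existence statement in (2) is Lemma \ref{l.exist}. It remains to remove the twist on the mirror, and we may assume that $\g$ is simple.

Suppose that $\m$ is not of type $E_8$. The ideal $\LI$ has integral infinitesimal character, so its Goldie rank equals $\dim V_y$ by \cite[Corollary 1.2]{Lo18}. By \cite[Theorems 1.2 and 2.1]{LP}, the index of the Azumaya algebra is at most $\dim V_y$ divided by the Goldie rank. So $\alpha_{\LI}$ vanishes on $X_{\LI}$ once equivariance is forgotten. By the transitivity above, $\vol_F(\cC_I,\alpha_{\LI})=\vol_F(\cC_I,0)$.

If $\m$ is of type $E_8$, then $\m\simeq\g$ and $R_I\simeq R_{\LI}$. Proposition \ref{p.micro} with $s=t=1$ gives $\cC_I=X_{\LI}=\cO$, and there is nothing to prove. This completes the proof of Theorem \ref{t.local}.

\section{Mirror symmetry for Hitchin systems}

\subsection{The moduli spaces}\label{s.moduli}

The augmentation ideal has $\xi=0$ and is dual to the augmentation ideal. Adding a point with this ideal changes neither moduli space. So we may assume that $k>0$ is even, and that $K_C$ and $D$ have square roots over $R$.

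Let $\cA$ be the Hitchin base for $K_C(D)$, which is the same for $G$ and $\LG$. Let $\cA^{\rm ani}\subset\cA$ be the anisotropic locus. This is the open set on which the cameral cover is generically \'etale and its monodromy fixes no nonzero vector of $\ft$.

Let $\mathbf P_i\subset\LG(\!(z)\!)$ be the parahoric subgroup attached to $\xi_i$. Its Levi quotient has Lie algebra $\m_i$. A parahoric Higgs bundle is a torsor $E$ under the corresponding group scheme on $C$, together with a section of $\ad E\otimes K_C(D)$.

Let $\cM$ be the stack of $K_C(D)$-twisted $G$-Higgs bundles, and ${}^L\!\cM$ the stack of parahoric Higgs bundles. In both cases we take the neutral component, restrict to $\cA^{\rm ani}$, and rigidify by the centre.

Both are Deligne--Mumford stacks, proper over $\cA^{\rm ani}$. For ordinary Higgs bundles see \cite{Fa,Ngo}. The parahoric case follows as in \cite{Yun}, because the stack with Iwahori level is proper and surjective over both the ordinary and the parahoric stack.

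Put $H=G_{\rm ad}^k$ and ${}^LH=\prod M_i$. The rest of this subsection applies to both sides, so we drop the superscript.

The residues define a map $\cM\to[\h/H]$. Equivalently, they define an $H$-torsor $\cM^{\rm fr}\to\cM$ and an equivariant map $\cM^{\rm fr}\to\h$. An automorphism of finite order that is central at one point is central, so $\cM^{\rm fr}$ is an algebraic space. Up to a free finite quotient, it is open in the cotangent stack of the stack of framed bundles. Hence it is smooth and symplectic, and the residue is the moment map. The action of $H$ is proper, so the moment map is smooth.

For an equivariant cover $X$ of an orbit in $\h$, the reduction
\[
\cM_X=[(\cM^{\rm fr}\times_\h X)/H]
\]
is a smooth symplectic Deligne--Mumford stack. Taking $X=\prod X_{I_i}$ and $X=\prod X_{\LI_i}$ defines the two spaces in Theorem \ref{t.global}. They have the same dimension by \eqref{eq.same}. The first is nonempty, since the residue map is open and its image contains $0$.

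\begin{lemma}\label{l.canonical}
A dense open substack $U\subset\cM_X$ is a variety. If $X$ is a nilpotent cover, then $U$, with its Liouville form and the Hitchin map $\pi:U\to\cA$, is canonical.
\end{lemma}
\begin{proof}
A nontrivial automorphism splits $\ad E$ into its fixed part and a nonzero complement $\mathcal V$. The invariant form embeds $\mathcal V$ in $\mathcal V^*$, so $\chi(\mathcal V)<0$ because the genus is at least two. The non-invariant part of the tangent space of $\cM_X$ has dimension at least $-2\chi(\mathcal V)>0$. Hence the generic stabilizers are trivial.

For the second claim, we show that the symplectic form is regular along every divisorial valuation of $U$ on which $\pi$ is integral. We may pass to a finite extension $\mathfrak r$ of the valuation ring.

By the theorems of Tsen and Steinberg, we may assume that the Higgs bundle is isomorphic to the Kostant section on a dense open subset of the generic fibre. Gluing the two gives a Higgs bundle on the regular surface $C_{\mathfrak r}$ minus finitely many points. It extends over these points. In the parahoric case, first choose compatible Iwahori reductions and extend the associated ordinary Higgs bundle. Then extend the reductions, using properness of the flag variety.

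Now choose framings over $\mathfrak r$. The residue is integral, so the point of $X$ extends to a resolution $\widetilde X$ that is proper over $\h$. The pullback of the symplectic form of $U$ is the difference of the pullbacks of the canonical form on the cotangent stack and of the form on $\widetilde X$. Both of these are regular.
\end{proof}

The two sides of Theorem \ref{t.global} are thus defined by \eqref{eq.Est}. The next lemma turns global integrals into orbital integrals.

\begin{lemma}\label{l.test}
For $\eta\in C_c^\infty(\cA^{\rm ani}(F))$ there is a test function $\phi_\eta$ with the following property. For every equivariant cover $X$ of a nilpotent or regular semisimple orbit, and every function $\psi$ on $[X/H](F)$,
\[
\int_{\cM_X(F)}(\eta\circ\pi)\,\psi=\sum_\beta\int_{X_\beta(F)}\phi_{\eta,\beta}\,\psi .
\]
\end{lemma}
\begin{proof}
We have $\cM(F)=\bigsqcup_\beta\cM^{\rm fr}_\beta(F)/H_\beta(F)$. We claim that the support of $\eta\circ\pi$ in $\cM_\beta^{\rm fr}(F)$ is compact modulo $H_\beta(F)$.

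The stack $\cM$ has a finite cover by a scheme, and all its $F$-points lift to that scheme over one finite Galois extension $F_1$. By properness, a sequence $m_j$ in the support has a subsequence for which $h_jm_j$ converges, with $h_j\in H_\beta(F_1)$. Since the action is proper, we may assume that the cocycles $h_j\sigma(h_j)^{-1}$ converge. Nearby cocycles are cohomologous through elements close to $1$. So $h_j$ lies in $H_\beta(F)$ up to a convergent left factor, which proves the claim.

We can therefore choose $\zeta_\beta\in C_c^\infty(\cM^{\rm fr}_\beta(F))$ whose integral along $H_\beta(F)$ is $\eta\circ\pi$. Let $\phi_{\eta,\beta}$ be the fibre integral of $\zeta_\beta$ along the moment map, using dual volume forms on $H$ and $\h^*$. It is locally constant because the moment map is smooth. The formula is Fubini's theorem for the Liouville measure of a symplectic reduction.
\end{proof}

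\subsection{Regular semisimple residues}

Let $\lambda$, $\xi$ and ${}^L\!\rho$ now denote $k$-tuples. Let $\gamma=(\gamma_i)=p^{2n}\gamma_w$ with $w\in\prod W_{\lambda_i}$, where $\gamma_w$ has regular reduction in $\g^k$. Denote by $\phi_\eta$ and ${}^L\phi_\eta$ the test functions on the two sides.

\begin{proposition}\label{p.regular}
We have $\mu_{\gamma,\lambda}(\phi_\eta)=\mu_{\gamma,{}^L\!\rho}({}^L\phi_\eta)$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing $\rho$.}
A point of $\cM(F)$ gives a torsor on $C_F$ under the adjoint group. Push the obstruction to lifting it to the simply connected group along the central character $\rho$. This gives a class in ${\rm Br}(C_F)[2]$, whose value at $x_i$ is $e^{2\pi i\langle\rho,c_i\rangle}$. The product of these values is $1$, because $D$ is divisible by $2$ in ${\rm Pic}(C_F)$. The same argument applies to ${}^L\!\cM$. So it suffices to prove
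\[
\mu_{\gamma,\xi}(\phi_\eta)=\mu_{\gamma,0}({}^L\phi_\eta).
\]

By Lemma \ref{l.test}, these are integrals over the reductions $\cM_\gamma$ and ${}^L\!\cM_\gamma$ at the orbit of $\gamma$. Both reductions fibre over the affine subspace $\cA_\gamma\subset\cA$ on which the values along $D$ are the invariants of $\gamma$. We compare the integrals fibre by fibre.

\medskip\noindent\emph{Step 2: the fibres.}
By Bertini's theorem, the cameral curve is smooth for $a$ in a dense open subset of $\cA_\gamma$. The Hitchin fibres are equidimensional \cite{Ngo}, so the remaining $a$ contribute a set of measure zero. Fix an $F$-point $a$ of this open set.

The Kostant section identifies the fibre of $\cM_\gamma$ with an abelian variety $A$. It is the neutral component of the coarse moduli space of torsors under the regular centralizer. Let ${}^L\!A$ be the analogous variety for $\LG$. Let $T_i\subset G_{\rm ad}$ be the centralizer of the residue at $x_i$. Restricting torsors to $D$ defines an extension of $A$ by $\prod T_i$. Its boundary map
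\[
c:A(F)\longrightarrow\textstyle\prod_i H^1(F,T_i)
\]
records the rational orbits of the residues.

By Donagi--Pantev \cite{DP} and Chen--Zhu \cite[\S3]{CZ}, there is a canonical isomorphism ${}^L\!A\simeq A^\vee$ that exchanges Hecke modifications with the line bundles obtained by restriction to points. Under it, our extension corresponds to the map
\[
{\rm AJ}:\textstyle\bigoplus_iX^*(T_i)\longrightarrow{}^L\!A
\]
given by Hecke modifications at the $x_i$.

Let $\delta\in H^1(F,\bigoplus X^*(T_i))$ be the class of the cocycle $\sigma\mapsto\sigma\xi-\xi$. The number $e^{2\pi i\langle\xi,c\rangle}$ is the Tate--Nakayama pairing of $\delta$ with $c$. By functoriality of cup products, the character $e^{2\pi i\langle\xi,c(\cdot)\rangle}$ of $A(F)$ corresponds to $\pm{\rm AJ}(\delta)$ under Tate's isomorphism
\[
H^1(F,A^\vee)\simeq{\rm Hom}_{\rm cont}(A(F),\C^\times).
\]

We claim that the fibre of ${}^L\!\cM_\gamma$ is an ${}^L\!A$-torsor with class $\pm{\rm AJ}(\delta)$. Since $\gamma_i$ is regular, an ordinary or parahoric Higgs field with residue $\gamma_i$ can be put in the form
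\[
(\gamma_i+z\,{}^L\ft[[z]])\,dz/z
\]
over $\overline F$, by a formal trivialization at $x_i$. This trivialization is unique up to ${}^LT[[z]]$. Regluing with $\mathbf P_i$ in place of $\LG[[z]]$ thus identifies the ordinary and the parahoric fibres over $\overline F$, compatibly with the action of ${}^L\!A$.

An element $\sigma$ of the Galois group changes $\gamma_i$ by some $v\in W_{\lambda_i}$. This element lifts to $\dot v$ in $\LG[[z]]$, and to $z^{\pm(v\xi_i-\xi_i)}\dot v$ in $\mathbf P_i$. So the two Galois actions differ by the Hecke modification of type $\pm(\sigma\xi-\xi)$, as claimed.

If ${\rm AJ}(\delta)\neq0$, both fibre integrals vanish. The first is the integral of a nontrivial character, and the second is taken over an empty set. If ${\rm AJ}(\delta)=0$, they are $\eta(a)\vol A(F)$ and $\eta(a)\vol{}^L\!A(F)$.

\medskip\noindent\emph{Step 3: the volumes.}
Fix a constant volume form on $\cA_\gamma$. The induced forms on the fibres are determined by the isomorphisms
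\[
{\rm Lie}\,A\simeq T_a^*\cA_\gamma\simeq{\rm Lie}\,{}^L\!A
\]
given by Hamiltonian vector fields.

A linear function on $\cA$ is a sum of pairings of invariant polynomials $P_j$ with principal parts $\ell_j$, which we may place away from $D$. By Hitchin's computation \cite{Hi}, its Hamiltonian vector field modifies the bundle by $\sum\ell_j\,dP_j$. On the cameral curve $\widetilde C$, both Lie algebras equal $H^1(\widetilde C,\ft\otimes\mathcal O_{\widetilde C})^W$, and this class involves only the restrictions of the $P_j$ to $\ft$. Hence the composite isomorphism is the one induced by $\ft\simeq{}^L\ft$.

A fixed integer multiple of this isomorphism is the differential of an isogeny $A\to{}^L\!A$ of fixed degree. For large $p$, the isogeny is \'etale on N\'eron models. The two volume forms are therefore the same multiple of the N\'eron forms, up to a unit. Moreover, the neutral components of the special fibres have the same number of points. The component groups are dual \cite{Mc}, so they also have the same number of points. Hence $\vol A(F)=\vol{}^L\!A(F)$.
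\end{proof}

\subsection{Passing to the nilpotent limit}

Apply Theorem \ref{t.limit} to $H$ and to ${}^LH$, with the external products of the ideals $I_i$ and $\LI_i$. By \eqref{eq.same} and Proposition \ref{p.regular}, the two sequences agree term by term on $\phi_\eta$ and ${}^L\phi_\eta$. Lemma \ref{l.test} identifies their limits, and we obtain
\[
\int_{\cM(G,\mathbf I)(F)}(\eta\circ\pi)\,\alpha=\int_{\cM(\LG,{}^L\mathbf I)(F)}(\eta\circ\pi)\,{}^L\alpha
\qquad\text{for all }\eta\in C_c^\infty(\cA^{\rm ani}(F)).
\]
This is the equality of measures announced in the introduction.

Now let $\eta$ increase to the characteristic function of $\cA^{\rm ani}(F)\cap\cA(\fo)$. By Lemma \ref{l.canonical} and dominated convergence, the two spaces have the same $\vol_F$. Lemma \ref{l.padic} completes the proof of Theorem \ref{t.global}.

\section{Special orbits}

Suppose that $\lambda$ is integral. Then $M=\LG_{\rm ad}$, and the varieties $X_I$ and $\cC_I=X_{\LI}$ cover the special orbits attached to the same two-sided cell. These orbits are Springer dual.

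\begin{example}
Let $I$ be the kernel of the surjection $U(\g)\to\cD(G/P)$. Then $B_I$ is the algebra of functions on the generic fibre of $T^*(G/P)\to\overline\cO$. So $X_I$ is the parabolic cover and $\alpha_I=0$. The ideal $\LI$ is obtained in the same way from the dual parabolic subgroup. Theorem \ref{t.global} thus gives an untwisted mirror theorem for strongly parabolic Hitchin systems in all types.
\end{example}

\begin{corollary}
In types $B$ and $C$, for integral $\lambda$, the degrees of $X_I$ and $X_{\LI}$ have product $|\bar A(\cO)|$, where $\bar A(\cO)$ is Lusztig's canonical quotient. Moreover, \cite[Conjecture 1.10]{FRW} holds.
\end{corollary}
\begin{proof}
By Proposition \ref{p.micro} with $s=t=1$, the degree of $X_I$ is the number of constituents of the left cell that are Springer representations of $\cO$.

We use Lusztig's symbols \cite[Chapters 4, 5 and 13]{Lu84}. Let $z_0<\dots<z_{2m}$ be the single entries for the family, so that $|\bar A(\cO)|=2^m$. The family embeds in the $\mathbb F_2$-space of even subsets of these entries. The Springer representations of the two special orbits form the subspaces spanned by the $\{z_{2i},z_{2i+1}\}$ and by the $\{z_{2i+1},z_{2i+2}\}$.

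A left cell is the subspace spanned by the $m$ arcs of a crossingless matching. It is also spanned by the intervals under these arcs. Each interval lies in one of the two complementary subspaces above, which gives the product formula.

If $\cO\subset\mathfrak{so}_{2n+1}$ is rigid and special, its quantization has integral infinitesimal character \cite{Lo18}. For the corresponding $I$ we have $X_I=\cO$, so $X_{\LI}$ has degree $|\bar A(\cO)|$. By \cite[Theorem 1.6(1)]{FRW} it is the universal cover. Part (i) of the conjecture is now Theorem \ref{t.local}(2). Part (ii) follows, because induction multiplies both stringy E-functions by ${\rm E}(T^*(G/P))={\rm E}(T^*(\LG/{}^LP))$.
\end{proof}

\begin{remark}
The corollary is symmetric in $B$ and $C$, whereas \cite[Proposition 1.9]{FRW} asserts an asymmetry. The discrepancies used there need to be corrected.

For $\cO_{[2^2,1^{2l}]}\subset\mathfrak{sp}_{2l+4}$, the discrepancies are $l$ and $2l+2$, rather than $2l$ and $2$. Indeed, the determinantal divisor has class $-2$ times the fundamental weight, and it has multiplicity two along the zero section. With these values, the computation of \cite[Proposition 5.14]{FRW} gives
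\[
\Est(\overline\cO_{[2^2,1^{2l}]})=\frac{(q^{l+1}+1)(q^{l+3}-1)(q^{2l+4}-1)\,q^{2l+3}}{(q^2-1)(q^{2l+3}-1)} .
\]
By \cite[Proposition 5.12]{FRW}, this equals the stringy E-function of the double cover of $\overline\cO_{[3,1^{2l+2}]}$.
\end{remark}

\end{document}
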